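# Subpolynomial Approximation of Undirected Cuts and Flows in Almost Logarithmic Space via Oblivious Retractions

Claude

*Autonomous unpublished manuscript*

## Abstract

We give deterministic algorithms that approximate the minimum $s$–$t$ cut, the maximum flow value, the sparsest cut and the maximum concurrent flow value of an undirected graph within a factor $n^{o(1)}$. For every fixed $\delta>0$, they run in $O(\log^{1+\delta}n)$ space.

To our knowledge, all earlier algorithms for these problems either use $\Omega(\log^2 n)$ space or lose a polynomial factor. Computing a minimum $s$–$t$ cut exactly in $o(\log^2 n)$ space would improve Savitch's theorem.

The results follow from a small-space construction of Räcke's distribution over decomposition trees. We cluster the graph by random walks, collapse the large clusters, and treat the small ones recursively with short vertex names. A ranking of the vertices ensures that the high congestion of random walks is paid only a few times.

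## 1 Introduction

Connectivity in undirected graphs is among the best understood problems in space complexity. Savitch's $O(\log^2 n)$ bound [Sav70] was lowered in several steps [NSW92, ATWZ00, Tri08] until Reingold [Rei08] reached $O(\log n)$. Effective resistances and random-walk probabilities are also computable in nearly logarithmic space [MRSV17, AKM+20].

Much less is known about the number of edges one must remove to separate $s$ from $t$. For polynomially bounded capacities, the reduction to bipartite matching [KUW86] and the algorithm of [FGT16] compute the minimum $s$–$t$ cut in $O(\log^2 n)$ space. Any improvement would also improve Savitch's theorem. Indeed, following [Lin09], replace each of the $m$ arcs $(u,v)$ of a digraph by the undirected edges $sv$, $uv$, $ut$. A cut with $j$ outgoing arcs then has capacity $m+2j$.

This reduction says nothing about approximation, which raises the following question.

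> *Can undirected cuts and flows be approximated within a subpolynomial factor in $o(\log^2 n)$ space?*

**Our results.** We answer yes, and reach space $O(\log^{1+\delta}n)$ for every fixed $\delta>0$. One structure, computed without knowing the demands, serves all the problems above. Our ratio is only slightly subpolynomial and the running time is quasi-polynomial. We output cuts and flow values, but not the flows themselves.

**Challenges.** The spectral quantities available in small space are polynomially far from cuts. Cheeger's inequality loses a square root, and an electrical flow can exceed the optimal congestion by a factor of order $\sqrt m$ [CKM+11].

Fast algorithms correct these errors by reweighting edges, or by building a hierarchy one level at a time. Each adaptive stage costs $\log n$ bits when simulated in small space, so we can afford only $o(\log n)$ stages. Every stage must therefore make a large amount of progress while losing a much smaller factor. Random walks alone do not achieve this. Walks of length $g^4$ find clusters that cut about a $g^{-2}$ fraction of the capacity, but they may cause congestion $g^4$.

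**Technical contribution.** We treat the random-walk clusters in two ways, depending on their size.

A cluster with at least $g^k$ vertices is collapsed along the walks. For large $k$, the loss $g^4$ is small compared with the drop in the number of vertices.

A smaller cluster is retracted onto its boundary by a more accurate algorithm that is less space-efficient. This is affordable because vertices inside the cluster have short names.

Both cases occur side by side in one graph. Two potential functions show that their losses can still be accounted for separately. As a result, an algorithm with space exponent $a$ yields one with exponent arbitrarily close to $2-1/a$, and repeating this drives the exponent to $1$.

**Formal statements of our results.** Decomposition trees and their quality are defined in Section 2.

**Theorem 1.1 (Räcke trees in small space).** *For every fixed $\delta>0$ there are $\gamma>0$ and a deterministic $O(\log^{1+\delta}n)$-space algorithm with the following guarantee. Given a connected undirected $n$-vertex graph with integer capacities in $[1,n^{O(1)}]$, it outputs a list of decomposition trees of quality*
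$$\alpha=n^{O(1/(\log\log n)^{\gamma})}=n^{o(1)}.$$

**Corollary 1.2 (Cuts and flows).** *In the same space one can compute $O(\alpha)$-approximations of:*

1. *a minimum $s$–$t$ cut and the maximum $s$–$t$ flow value;*
2. *a sparsest cut for arbitrary polynomially bounded integer demands, and a cut of minimum conductance;*
3. *the maximum concurrent multicommodity flow value for such demands.*

### 1.1 Related Work

Decomposition trees are due to Räcke [Räc02, Räc08], who obtained quality $O(\log n)$ in polynomial time. Mądry [Mąd10] traded quality for speed through a multilevel construction. The expander hierarchy of [GRST21] introduced boundary-linked clusters to separate the losses that multiply across levels from those that do not. Our treatment of small clusters has the same purpose. Parallel constructions [AKL+24] have polylogarithmic depth, which does not give $o(\log^2 n)$ space.

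Our intermediate object is a flow sparsifier given as a mixture of $0$-extensions. Such sparsifiers were introduced and constructed in [Moi09, LM10, CLLM10, EGK+10, MM10].

We borrow several other techniques:

- Shrinking a graph in few stages by exploring small neighborhoods goes back to [NSW92].
- Bounding the gradient of a random walk by its entropy growth is from [EK10, BDKY15].
- We round distributions by correlated sampling [BCFM00, Ind01, KT02].
- A level-weighted potential over a few rounds of random clustering is used in [ZGY+22] to analyze an $\ell_1$-oblivious routing.

A recent preprint proves $\mathsf L=\mathsf{BPL}$ [Ope26]. We do not use it, and we know of no randomized logspace algorithm with a subpolynomial ratio for our problems. The low-memory flow algorithms of [BSW26] work in the different regime of polynomial space.

## 2 Preliminaries

**Networks.** A *network* $G=(V,c)$ assigns an integer capacity $c_{uv}\ge0$ to each unordered pair of distinct vertices. Sums over $uv$ range over these pairs. We write $\deg(v)=\sum_u c_{uv}$ and $W(G)=\sum_{uv}c_{uv}$, and $c(\partial A)$ is the capacity leaving a set $A$.

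The *size* of $G$ is $|V|+W(G)$. Algorithms receive an upper bound $N$ on the size. In Theorem 1.1 we have $N=n^{O(1)}$. The notation $\tilde O$ hides factors $(\log\log N)^{O(1)}$.

**Semimetrics and congestion.** A semimetric satisfies the metric axioms, except that distinct points may have distance zero. For a semimetric $d$ on $V$, put
$$\langle G,d\rangle=\sum_{uv}c_{uv}\,d(u,v).$$
Demands $D$ are treated as a second network on $V$. By linear programming duality [LLR95], the least congestion with which $D$ can be routed in a connected network $G$ is
$$\operatorname{cong}(D)=\max_{d:\ \langle G,d\rangle>0}\ \frac{\langle D,d\rangle}{\langle G,d\rangle}.\tag{1}$$

For a map $\pi:V\to V$, the network $\pi(G)$ is obtained by moving each edge $uv$ to $\pi(u)\pi(v)$ and discarding loops. It has the same vertex set $V$, and
$$\langle\pi(G),d\rangle=\sum_{uv}c_{uv}\,d(\pi(u),\pi(v)).$$

**Decomposition trees.** A *decomposition tree* $T$ is a rooted tree whose nodes are labeled by nonempty subsets of $V$. The root is $V$, the children of a node partition it, and the leaves are the singletons. Each node $A$ has a location $p(A)\in V$, and the leaf $\{v\}$ has location $v$. Writing $A^+$ for the parent of $A$, put
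$$\langle T,d\rangle=\sum_{A\text{ non-root}}c(\partial A)\,d(p(A),p(A^+)).$$
A list of trees has *quality* $\alpha$ if a uniformly random member satisfies $\mathbb E\langle T,d\rangle\le\alpha\langle G,d\rangle$ for every $d$. By (1), this is Räcke's condition that the average tree can be routed in $G$ with congestion $\alpha$.

**Space-bounded computation.** The input is read-only, the output is write-only, and only the work tape counts. An algorithm using space $S\ge\log N$ has output length $2^{O(S)}$. We use the standard composition rule: $t$ such computations, each reading the output of the previous one, can be composed in space $O(tS)$ by recomputing bits on demand.

To sample from a list of length $m$, we reduce a uniform integer from a range of size at least $m$ modulo $m$. Every entry then has probability at most $2/m$.

**Theorem 2.1 ([AKM+20]).** *Given an undirected multigraph of description length $N^{O(1)}$, possibly with loops, and $s\le N^{O(1)}$, the $s$-step random-walk probabilities can be computed to any fixed inverse-polynomial additive error in deterministic space $\tilde O(\log N)$.*

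**Theorem 2.2 ([CKR04]).** *For every network $G$, nonempty $K\subseteq V$ and semimetric $d$ on $V$, there is a map $\pi:V\to K$ fixing $K$ pointwise with $\langle\pi(G),d\rangle\le O(\log(2|K|))\,\langle G,d\rangle$.*

## 3 Oblivious Retractions via Random-Walk Clustering

### 3.1 Definition

**Definition 3.1.** Let $K\subseteq V$ be a nonempty set of *terminals*. A *retraction* is a map $V\to K$ that fixes $K$ pointwise. A nonempty list of retractions has *loss* $\lambda$ if a uniformly random member $\pi$ satisfies
$$\mathbb E\langle\pi(G),d\rangle\le\lambda\langle G,d\rangle\qquad\text{for every semimetric }d.$$
A *retractor* is a deterministic algorithm that outputs such a list given $G$, $K$ and $N$.

The list is oblivious in that it does not depend on $d$. Exhaustive search gives a first retractor.

**Lemma 3.2.** *There is a retractor with loss $O(\log N)$ and space $N^{O(1)}$.*

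We also need the following random partition. Both lemmas are proved in Appendix A.

**Lemma 3.3 (Clustering).** *Let $g\le N$ and $\kappa\le N^{O(1)}$ be positive integers, and let $X\subseteq V$ consist of vertices of degree at most $\kappa$. There is a random map $z:X\to X$, computable from an $O(\log N)$-bit seed in space $\tilde O(\log N)$, such that:*

*(a)* $\displaystyle\mathbb E\sum_{uv\subseteq X,\ z(u)\ne z(v)}c_{uv}\le O(\log^2N)\,\frac{\kappa|X|}{g^2}$;

*(b) for every semimetric $d$,* $\displaystyle\ \mathbb E\sum_{u\in X}\kappa\, d(u,z(u))\le O(\log N)\,g^4\sum_{uv\subseteq X}c_{uv}\,d(u,v)$.

The nonempty fibers of $z$ are called *clusters*. The common value of $z$ on a cluster is its *center*, which need not belong to the cluster.

### 3.2 Construction

Fix integers $g,k\ge2$, put $B=g^k$, and assume $B^4\le N$. Suppose we have an *inner retractor* with loss $\lambda_0\ge1$ and space $S_0\ge\log B$ on networks of size at most $B^4$.

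**The state.** The algorithm repeatedly replaces the current network $G$ by an image $\pi(G)$. It keeps an integer *rank* $h(v)\ge0$ for each non-terminal, and a threshold $\theta$ that is an integer power of $g$, possibly below $1$. It maintains
$$\deg(v)\le\theta g^{3h(v)}\quad(v\notin K),\qquad\qquad Z:=\sum_{v\notin K}g^{h(v)}\le N^4.\tag{2}$$
Terminals have the fixed rank $H=\lfloor4\log_gN\rfloor+1$, which by (2) exceeds every other rank. Let $X_i$ be the set of non-terminals of rank $i$, and let $\kappa_i=\theta g^{3i}$ be their degree bound.

**Local networks.** Let $C\subseteq X_i$ have fewer than $B$ vertices. We measure its capacities in units of $\sigma=\kappa_i/(g^2B)$. For $u,v\in C$, define:

- $c^{\rm in}_{uv}=\sigma\lfloor c_{uv}/\sigma\rfloor$, the *inner part* of the edge $uv$;
- $\operatorname{out}(v)=\deg(v)-\sum_{u\in C}c^{\rm in}_{uv}$;
- $\operatorname{up}(v)$, the capacity from $v$ to vertices of higher rank, including terminals;
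- $a_v=\lfloor\operatorname{up}(v)/\sigma\rfloor$ and $b_v=\lceil\operatorname{out}(v)/\sigma\rceil-a_v\ge0$.

The *local network* $G_C$ contains $C$ with capacities $c^{\rm in}_{uv}/\sigma$. Each $v\in C$ has a pendant terminal $v^-$ attached with capacity $b_v$. If $a_v>0$, it also has a pendant terminal $v^+$ attached with capacity $a_v$. These are all the terminals of $G_C$. By construction,
$$\operatorname{out}(v)\le\sigma(a_v+b_v).\tag{3}$$
The size of $G_C$ is at most $3B+B(g^2B+1)\le B^4$, so the inner retractor applies to it.

**Algorithm 1 (One sampled retraction).** Start with $h=0$ on non-terminals, and let $\theta$ be the least power of $g$ that is at least $N$. Perform $\tau=\lceil15\log_gN\rceil$ rounds. Each round uses fresh randomness to build a map $\pi:V\to V$ as follows.

1. Let $\pi$ fix the terminals. Let it also fix $X_i$ whenever $\kappa_i<1$, in which case these vertices are isolated. Cluster every other $X_i$ by Lemma 3.3 with $\kappa=\kappa_i$.
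2. A cluster is *large* if it has at least $B$ vertices. Map all its vertices to its center.
3. For every remaining *small* cluster $C$, sample a retraction $\rho$ of $G_C$ from the list of the inner retractor. For each $v\in C$ with $a_v>0$, sample a neighbor $y(v)$ of higher rank, choosing $y$ with probability at most $2c_{vy}/\operatorname{up}(v)$. For $u\in C$, set
$$\pi(u)=\begin{cases}v&\text{if }\rho(u)=v^-,\\ y(v)&\text{if }\rho(u)=v^+.\end{cases}$$
4. Put $G'=\pi(G)$ and $\theta'=\theta/g$. For $x\notin K$, let $h^\circ(x)=h(x)+k$ if $x$ is the center of a large cluster, and $h^\circ(x)=h(x)$ otherwise. Let $h'(x)$ be the least integer $j\ge h^\circ(x)$ with $\deg'(x)\le\theta'g^{3j}$.
5. Abort if $Z'>N^4$. Otherwise continue with $G'$, $h'$ and $\theta'$.

Finally, compose the $\tau$ maps, and send every vertex whose image is a non-terminal to one fixed terminal.

**Choosing the random bits.** A round uses three independent seeds: one for the clustering, one index for the lists of the inner retractor, and one index for the choices $y(v)$. To choose $y(v)$, we sample from a list containing $c_{vy}$ copies of each eligible $y$. All ranks and clusters share these seeds. This is harmless because the analysis uses only linearity of expectation across ranks and clusters.

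**Theorem 3.4.** *Let $\Lambda=C_0\lambda_0\log^2N$, where $C_0$ is a sufficiently large absolute constant, and suppose $\Lambda\le g^{1/8}$. The outputs of Algorithm 1 over all non-aborting seed sequences form a list of loss at most $2N^{20/k}\Lambda^\tau$. This list can be printed in space $O\big(\tau\,(S_0+\tilde O(\log N))\big)$.*

**An outline of the analysis.** The threshold $\theta$ drops by a factor $g$ in every round. A vertex whose degree does not follow is promoted, which increases $Z$. We show that $Z$ grows in expectation only by a factor $\Lambda$, which is much less than $g$. Hence the degree bounds in (2) eventually fall below $1$, and only edges between terminals remain.

To bound the loss, we discount each edge by a factor $g^{4/k}$ per unit of rank. The center of a large cluster gains $k$ ranks, and this discount cancels the factor $g^4$ in Lemma 3.3(b). Ranks never exceed $H$, so removing all discounts at the end costs only $N^{O(1/k)}$.

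### 3.3 Proving the guarantees of Algorithm 1

The next two lemmas concern a single round, started from a fixed state satisfying (2). Primes denote values after Step 4.

**Lemma 3.5 (Rank analysis).** $\mathbb E Z'\le\Lambda Z$.

*Proof.* A large cluster in $X_i$ has at least $g^k$ vertices. Its center contributes $g^{i+k}$ to $\sum_xg^{h^\circ(x)}$, which is at most the contribution of the cluster to $Z$. Thus $\sum_{x\notin K}g^{h^\circ(x)}\le2Z$.

If $h'(x)=j>h^\circ(x)$, then $\deg'(x)>\theta'g^{3(j-1)}$ by minimality of $j$. Therefore
$$g^j\le\frac{g\,\deg'(x)\,g^{-2(j-1)}}{\theta'}\le\frac{g^2}{\theta}\deg'(x)\,g^{-2h^\circ(x)}.$$
It follows that
$$Z'\le2Z+\frac{g^2}{\theta}Y,\qquad\text{where }Y=\sum_{x\notin K}\deg'(x)\,g^{-2h^\circ(x)}.$$
It remains to show $\mathbb EY\le O(\lambda_0\log^2N)\,\theta Z/g^2$. We will use
$$\sum_{v\notin K}\deg(v)\,g^{-2h(v)}\le\sum_i\kappa_i|X_i|\,g^{-2i}=\theta Z.\tag{4}$$

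Divide the clustered vertices into *groups*. Each large cluster is one group, and each small cluster is divided according to the value of $\rho$. The map $\pi$ is constant on groups. For $x\notin K$, the degree $\deg'(x)$ is at most the sum of $c(\partial U)$ over the groups $U$ mapped to $x$.

*Groups that move up.* A large cluster in $X_i$, or a group in $X_i$ retracted to some $v^+$, is mapped to a terminal or to a vertex with $h^\circ\ge i+1$. We bound $c(\partial U)$ by the total degree of $U$. By (4), all such groups together contribute at most $\theta Z/g^2$ to $Y$.

*Groups that stay.* Fix a small cluster $C\subseteq X_i$, and let $U_v=\{u\in C:\rho(u)=v^-\}$. By (3), $c(\partial U_v)/\sigma$ is at most the capacity leaving $U_v$ in $G_C$. Every edge leaving $U_v$, except possibly $vv^-$, also leaves $U_v\cup\{v^-\}$. Hence
$$c(\partial U_v)\le\sigma\big(\deg_{\rho(G_C)}(v^-)+b_v\big).$$
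Consider the semimetric on $G_C$ in which the distance between two distinct points is the number of them that have the form $v^-$. Under it, $G_C$ has cost $\sum_vb_v$ and $\rho(G_C)$ has cost $\sum_v\deg_{\rho(G_C)}(v^-)$. So, conditioned on the clustering,
$$\mathbb E\sum_{v\in C}c(\partial U_v)\le(2\lambda_0+1)\sum_{v\in C}\sigma b_v.\tag{5}$$

Let $\operatorname{cross}(v)$ be the capacity from $v$ to other clusters of $X_i$, and let $\operatorname{down}(v)$ be the capacity from $v$ to lower ranks. The definition of $b_v$ involves at most $|C|+1\le B$ roundings, each by less than $\sigma$. Hence
$$\sigma b_v\le\operatorname{cross}(v)+\operatorname{down}(v)+\kappa_i/g^2.$$
Multiply by $g^{-2i}$ and sum over all small clusters of all ranks. The three terms are bounded as follows.

- By Lemma 3.3(a) and (4), the first has expected sum $O(\log^2N)\,\theta Z/g^2$.
- For the second, charge each edge to its endpoint of lower rank, where its weight in (4) is at least $g^2$ times larger. The sum is at most $\theta Z/g^2$.
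- The third sums to at most $\theta Z/g^2$ by (4).

The group $U_v$ is mapped to $v$, and $h^\circ(v)\ge i$. So these bounds and (5) give the required estimate for $\mathbb EY$. ∎

Now fix a semimetric $d$ on $V$. Put $\omega_i=g^{-4i/k}$ and $\omega(v)=\omega_{h(v)}$.

**Definition 3.6 (Discounted cost).** $\displaystyle\Psi=\sum_{uv}c_{uv}\min\{\omega(u),\omega(v)\}\,d(u,v)$.

**Lemma 3.7 (Cost analysis).** $\mathbb E\Psi'\le\Lambda\Psi$.

*Proof.* Ranks never decrease, and $\pi$ never maps a vertex to one of lower rank. Hence $\omega'(x)\le\omega(x)$ and $\omega'(\pi(u))\le\omega(u)$.

Set $c^{\rm in}_{uv}=0$ unless $u$ and $v$ lie in the same small cluster, and set $\operatorname{out}(u)=\deg(u)$ outside small clusters. On the part $c_{uv}-c^{\rm in}_{uv}$ of each edge, apply
$$d(\pi(u),\pi(v))\le d(\pi(u),u)+d(u,v)+d(v,\pi(v)).$$
This gives
$$\begin{aligned}\Psi'\le\Psi&+\sum_u\operatorname{out}(u)\,\omega'(\pi(u))\,d(u,\pi(u))\\&+\sum_{uv}c^{\rm in}_{uv}\min\{\omega'(\pi(u)),\omega'(\pi(v))\}\,d(\pi(u),\pi(v)).\end{aligned}\tag{6}$$

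*Large clusters.* If $u\in X_i$ lies in a large cluster, then $\operatorname{out}(u)\le\kappa_i$ and $\omega'(\pi(u))\le\omega_ig^{-4}$. By Lemma 3.3(b), these vertices contribute in expectation at most
$$O(\log N)\sum_i\omega_i\sum_{uv\subseteq X_i}c_{uv}\,d(u,v)\le O(\log N)\,\Psi.$$

*Small clusters.* Condition on the clustering, and fix a small cluster $C\subseteq X_i$. For $v\in C$ with $a_v>0$, let
$$\ell_v=\mathbb E\big[\omega(y(v))\,d(v,y(v))\big]/\omega_i.$$
Put $\ell_v=0$ if $a_v=0$. Extend $d|_C$ to a semimetric $\hat d$ on $G_C$ by attaching $v^-$ to $v$ with length $0$ and $v^+$ to $v$ with length $\ell_v$. The semimetric $\hat d$ does not depend on $\rho$.

Fix $\rho$ and take expectations over the choices $y(\cdot)$. We claim that for $u,w\in C$,
$$\mathbb E\big[\omega'(\pi(u))\,d(u,\pi(u))\big]\le\omega_i\,\hat d(u,\rho(u)),$$
$$\mathbb E\big[\min\{\omega'(\pi(u)),\omega'(\pi(w))\}\,d(\pi(u),\pi(w))\big]\le\omega_i\,\hat d(\rho(u),\rho(w)).$$
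The second bound is trivial if $\rho(u)=\rho(w)$. In all other cases, apply the triangle inequality through the vertices of $C$ to which the terminals involved are attached. The step inside $C$ has weight at most $\omega_i$. A step from $v$ to $y(v)$ has weight at most $\omega(y(v))$, so its expected cost is at most $\omega_i\ell_v$. This proves the claim.

Next, (3) and the triangle inequality give
$$\operatorname{out}(u)\,\hat d(u,\rho(u))\le\sigma\big(b_u\,\hat d(u^-,\rho(u))+a_u\,\hat d(u^+,\rho(u))+a_u\ell_u\big),$$
where terms with $a_u=0$ are omitted. So the expected contribution of $C$ to the two sums in (6) is at most
$$\omega_i\sigma\big(\langle\rho(G_C),\hat d\rangle+\langle G_C,\hat d\rangle\big).$$
Averaging over $\rho$ bounds this by $(2\lambda_0+1)\,\omega_i\sigma\langle G_C,\hat d\rangle$. Finally,
$$\omega_i\sigma\langle G_C,\hat d\rangle\le\sum_{uv\subseteq C}c_{uv}\,\omega_i\,d(u,v)+2\sum_{v\in C}\ \sum_{y:\,h(y)>i}c_{vy}\,\omega(y)\,d(v,y).$$
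Each edge on the right carries its weight from Definition 3.6, and it appears for at most one cluster. All small clusters therefore contribute at most $2(2\lambda_0+1)\Psi$. ∎

*Proof of Theorem 3.4.* Since $g^\tau\le N^{16}$ and $\Lambda\le g^{1/8}$, we have $\Lambda^\tau\le N^2$. If the algorithm aborts, freeze $Z$ at its last computed value and set $\Psi=0$.

Initially $Z\le N$. By Lemma 3.5, the final expectation of $Z$ is at most $N^3$. By Markov's inequality, the algorithm aborts with probability at most $1/N\le1/2$.

Suppose it does not abort. Initially $\theta\le N^2$, so at the end $\theta\le N^{-13}$. By (2), every non-terminal then has degree at most $\theta Z^3<1$, and is isolated. Redirecting these vertices to a terminal does not change the final network. Thus the output is a retraction $\Pi$ with
$$\Psi_{\rm final}=\omega_H\langle\Pi(G),d\rangle,$$
where $G$ is the input network. Since $g^H\le N^5$, we have $\omega_H\ge N^{-20/k}$. Initially $\Psi\le\langle G,d\rangle$. Lemma 3.7 and conditioning on not aborting give
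$$\mathbb E\langle\Pi(G),d\rangle\le2N^{20/k}\Lambda^\tau\langle G,d\rangle.$$

For the space bound, describe a state by the current network, the ranks, $\theta$ and the map composed so far. Its length is $N^{O(1)}$, and every $\kappa_i$ in use is at most $N^{14}$. Given its seeds, a round is a composition of a constant number of the following computations:

- the clustering of Lemma 3.3;
- logspace operations, including renaming the vertices of a cluster and writing down $G_C$;
- the inner retractor, run on one cluster at a time, with $O(S_0)$-bit counters for its output.

So a round takes space $O(S_0)+\tilde O(\log N)$, and its seeds have $O(S_0+\log N)$ bits. We enumerate all seed sequences and apply the composition rule to the $\tau$ rounds. ∎

## 4 Retractions in Almost Logarithmic Space

We now apply Theorem 3.4 a constant number of times. Write $q=\log\log N$. We say that a loss $N^{\varepsilon}$ has *exponent* $\varepsilon$.

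**Theorem 4.1.** *For every fixed $\delta>0$ there are $\gamma>0$ and a retractor with exponent $O(q^{-\gamma})$ and space $O(\log^{1+\delta}N)$.*

*Proof.* Suppose an existing retractor has exponent $\varepsilon$ and space $S_0$ for the size bound $2^b\le N$. Choose $2\le k\le b/8$ and put $g=2^{\lfloor b/(4k)\rfloor}$, so that $B^4\le2^b$. Then
$$\frac{\log\Lambda}{\log g}=O\Big(k\varepsilon+\frac{kq}{b}\Big),\qquad\tau=O\Big(\frac{k\log N}{b}\Big).$$
If the first quantity tends to zero, Theorem 3.4 applies for large $N$. It gives a retractor with
$$\text{exponent }O\Big(\frac1k+k\varepsilon+\frac{kq}{b}\Big)\quad\text{and space }O\Big(\frac{k\log N}{b}\big(S_0+\tilde O(\log N)\big)\Big).\tag{7}$$
For bounded $N$ we use Lemma 3.2 instead. The parameters below are rounded to integers.

*First application.* Use Lemma 3.2 as the inner retractor, with $b=q^2$ and $k=q^{1/2}$. Here $\varepsilon=O(\log b/b)$ and $S_0=2^{O(b)}$. By (7), we obtain exponent $O(q^{-1/2})$ and space $2^{O(q^2)}$.

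*Second application.* Use the retractor just obtained, with $b=2^{\eta\sqrt q}$ and $k=q^{1/8}$. For a small enough constant $\eta>0$, we have $S_0=2^{O(\log^2b)}\le\log N$. Also $\varepsilon=O((\log b)^{-1/2})=O(q^{-1/4})$. We obtain exponent $O(q^{-1/8})$ and space $O(\log^2N)$.

*Further applications.* Call $a\in(1,2]$ *attainable* if, for some $\gamma>0$, there is a retractor with exponent $O(q^{-\gamma})$ and space $O(\log^aN)$. We have just shown that $2$ is attainable.

Given an attainable $a$, take $b=\log^{1/a}N$ and $k=q^{\gamma/2}$. Then $S_0=O(\log N)$ and $\varepsilon=O(q^{-\gamma})$. By (7), we obtain exponent $O(q^{-\gamma/2})$ and space $\tilde O(\log^{2-1/a}N)$. Hence every number in $(2-1/a,\,2]$ is attainable.

The infimum $a^*$ of the attainable numbers therefore satisfies $a^*\le2-1/a^*$. This is equivalent to $(a^*-1)^2\le0$, so $a^*=1$. ∎

## 5 Decomposition Trees, Cuts and Flows

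*Proof of Theorem 1.1.* Let $N$ be the size of $G$, which we may assume is large. Take the retractor of Theorem 4.1 for $\delta/2$, and let $\gamma'$ be the corresponding constant. Put $r=\lceil(\log\log N)^{\gamma'/2}\rceil$. On networks of size at most $N^3$, the retractor has loss $\lambda=N^{O(1/r^2)}$. Choose a power of two $g$ with $N^{2/r}\le g\le N^{3/r}$. For large $N$,
$$2\lambda/g\le\tfrac12N^{-1/r}.$$

Start with $G_0=G$. For $j=0,\dots,r-1$, form a network $G_j^*$ by multiplying all capacities of $G_j$ by $g$ and attaching to each $v$ a pendant terminal $v^*$ with capacity $\deg_{G_j}(v)$. Its size is at most $N^3$. Sample a retraction $\rho$ of $G_j^*$, define $\pi_j(v)=x$ when $\rho(v)=x^*$, and put $G_{j+1}=\pi_j(G_j)$.

We apply the loss guarantee to two semimetrics, conditioning on $G_j$. First, extend any $d$ on $V$ by placing $v^*$ at $v$. This gives
$$\mathbb E\Big[g\langle G_{j+1},d\rangle+\sum_v\deg_{G_j}(v)\,d(v,\pi_j(v))\Big]\le2\lambda g\,\langle G_j,d\rangle.\tag{8}$$
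Second, let the distance between two distinct points be the number of them that are terminals. Then $G_j^*$ has cost $2W(G_j)$, and its image has cost at least $2gW(G_{j+1})$. This gives
$$\mathbb EW(G_{j+1})\le(2\lambda/g)\,W(G_j).$$
Consequently $\mathbb EW(G_r)\le1/2$, and $W(G_r)=0$ with probability at least $1/2$. In that case $\pi_{r-1}\circ\dots\circ\pi_0$ is constant, because $G$ is connected.

For each such outcome, we output the following tree. Its nodes at height $j$ are the nonempty fibers of $\pi_{j-1}\circ\dots\circ\pi_0$, and each fiber is located at its image. At height $0$ the map is the identity. A node $A$ at height $j$ with location $x$ has $c(\partial A)=\deg_{G_j}(x)$. Therefore
$$\langle T,d\rangle=\sum_{j<r}\sum_x\deg_{G_j}(x)\,d(x,\pi_j(x)).$$
By (8), $\mathbb E\langle G_j,d\rangle\le(2\lambda)^j\langle G,d\rangle$. Applying (8) once more, and conditioning on $W(G_r)=0$, bounds the quality by
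$$2rg(2\lambda)^r=N^{O(1/r)}.$$
Enumerating the $r$ list indices and composing the $r$ stages takes space $O(r\log^{1+\delta/2}N)=O(\log^{1+\delta}n)$. The theorem follows with $\gamma=\gamma'/2$. ∎

*Proof of Corollary 1.2.* Given nonzero demands $D$, scan all nodes $A\ne V$ of all trees in the list. Output one that maximizes $D(\partial A)/c(\partial A)$, and call the maximum $\beta$.

The path between the leaves $\{u\}$ and $\{v\}$ consists of the edges above the nodes that contain exactly one of $u,v$. By the triangle inequality, every tree $T$ in the list and every $d$ satisfy
$$\langle D,d\rangle\le\sum_{A\text{ non-root}}D(\partial A)\,d(p(A),p(A^+))\le\beta\,\langle T,d\rangle.$$
Averaging over $T$ and using (1), we get
$$\beta\le\max_{\emptyset\ne U\subsetneq V}\frac{D(\partial U)}{c(\partial U)}\le\operatorname{cong}(D)\le\alpha\beta.$$
Thus the output is an $\alpha$-approximate sparsest cut, and $1/\beta$ approximates the maximum concurrent flow value $1/\operatorname{cong}(D)$ within a factor $\alpha$.

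A unit demand between $s$ and $t$ gives the minimum $s$–$t$ cut and the maximum flow value. The demands $D_{uv}=\deg(u)\deg(v)$ give the conductance, with an additional factor $2$. ∎

## A Deferred Proofs

*Proof of Lemma 3.2.* The existence argument is the minimax argument of [LM10, EGK+10]. Semimetrics with values in $[0,1]$ form a polytope, and $\langle\pi(G),d\rangle-\lambda\langle G,d\rangle$ is linear in $d$. By Theorem 2.2 and the minimax theorem, some distribution over retractions has loss $\lambda=O(\log N)$.

By Carathéodory's theorem, we may take its support to have size $m\le|V|^2$, with probabilities $p_1,\dots,p_m$. Take $\lfloor2mp_j\rfloor$ copies of the $j$th retraction. The resulting list has length between $m$ and $2m$, and loss at most $2\lambda$.

Whether a given list has a given loss can be decided by a polynomial-size linear program over $d$. We try the losses $1,2,\dots$ in order, searching all lists of length at most $2|V|^2$ for each. This takes polynomial space. ∎

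The proof of Lemma 3.3 uses a weak form of min-wise independence.

**Lemma A.1.** *Let $\Omega$ be a field of order $2^b$. There is a random ordering of $\Omega$, computable from $3b$ random bits in space $O(b)$, with the following property. For every $A\subseteq\Omega$ and $x\in A$, the probability that $x$ is the first element of $A$ is at most $(3+\ln|\Omega|)/|A|$.*

*Proof.* Evaluate a random polynomial of degree at most two at all points of $\Omega$, in a fixed order. This gives a $3$-wise independent uniform sequence $x_1,\dots,x_{|\Omega|}$. Order the elements by first appearance, and put those that never appear last, in a fixed order.

Conditioned on $x_j=x$, the earlier terms are uniform and pairwise independent. For $j\ge2$, Chebyshev's inequality shows that they all miss $A$ with probability at most $|\Omega|/((j-1)|A|)$. Likewise, the whole sequence misses $A$ with probability at most $1/|A|$. So the probability in question is at most
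$$\frac1{|\Omega|}+\sum_{j=2}^{|\Omega|}\frac1{(j-1)|A|}+\frac1{|A|}\le\frac{3+\ln|\Omega|}{|A|}.\qquad∎$$

*Proof of Lemma 3.3.* For distinct $u,v\in X$, let $Q(u,v)=c_{uv}/(2\kappa)$. Choose the diagonal so that every row sums to one. Then $Q$ is symmetric, $Q(u,u)\ge1/2$, and $Q$ is the random walk on a $2\kappa$-regular multigraph with loops. Put $t=g^4$ and $P=\frac1t\sum_{s=0}^{t-1}Q^s$. Let $P_u$ denote row $u$ of $P$.

*Adjacent rows are close on average.* Fix $x\in X$, and let $f_s=Q^s(\cdot,x)$, which is a probability vector. Define two probability distributions on $X\times X$:
$$\mu(u,v)=Q(u,v)f_s(v),\qquad\nu(u,v)=Q(u,v)f_{s+1}(u).$$
Their relative entropy is
$$\sum_{u,v}Q(u,v)f_s(v)\ln\frac{f_s(v)}{f_{s+1}(u)}=\operatorname{Ent}(f_{s+1})-\operatorname{Ent}(f_s)=:\Delta_s,$$
where $\operatorname{Ent}$ is Shannon entropy. Pinsker's inequality gives $\|\mu-\nu\|_1\le\sqrt{2\Delta_s}$. Keeping only the diagonal terms gives $\|f_s-f_{s+1}\|_1\le2\|\mu-\nu\|_1$. Hence
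$$\sum_{u,v}Q(u,v)\,|f_s(u)-f_s(v)|\le\|f_s-f_{s+1}\|_1+\|\mu-\nu\|_1\le3\sqrt{2\Delta_s}.$$
The numbers $\Delta_s$ sum to at most $\ln N$. Averaging over $s<t$ by concavity of the square root, and summing over $x$, we obtain
$$\sum_{uv\subseteq X}c_{uv}\,\|P_u-P_v\|_1\le\frac{3\kappa|X|\sqrt{2\ln N}}{g^2}.\tag{9}$$

*Walks are short on average.* The uniform distribution is stationary for $Q$. Applying the triangle inequality along each walk therefore gives
$$\sum_{u,x}P(u,x)\,d(u,x)\le t\sum_{u,v}Q(u,v)\,d(u,v)=\frac{g^4}{\kappa}\sum_{uv\subseteq X}c_{uv}\,d(u,v).\tag{10}$$

*Rounding.* Let $M=N^4$. Use Theorem 2.1 to estimate $P$ within $1/M$. Subtract $1/M$, round down to a multiple of $1/M$, and replace negative values by zero. The result $\tilde P$ satisfies
$$P-3/M\le\tilde P\le P$$
entrywise. Define
$$A_u=\{(x,j):x\in X,\ 1\le j\le M\tilde P(u,x)\}.$$
Then $|A_u|\ge M/2$. View $X\times\{1,\dots,M\}$ as a subset of a field of characteristic two and order $N^{O(1)}$, and order this field by Lemma A.1. Let $z(u)$ be the first coordinate of the first element of $A_u$. This is computable from an $O(\log N)$-bit seed in space $\tilde O(\log N)$.

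Lemma A.1 gives $\Pr[z(u)=x]\le O(\log N)\,P(u,x)$. Together with (10), this proves (b).

If $z(u)\ne z(v)$, then the first element of $A_u\cup A_v$ lies in the symmetric difference of the two sets. By Lemma A.1,
$$\Pr[z(u)\ne z(v)]\le O(\log N)\,\|\tilde P_u-\tilde P_v\|_1\le O(\log N)\big(\|P_u-P_v\|_1+6N^{-3}\big).$$
Multiply by $c_{uv}$ and sum. Using (9), $\sum_{uv\subseteq X}c_{uv}\le\kappa|X|$ and $g\le N$, we obtain (a). ∎
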